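\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\FL}{\mathbf L}
\newcommand{\FP}{\mathbf P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cD}{\mathcal D}
\newcommand{\lv}{\langle v\rangle}
\allowdisplaybreaks

\begin{document}

\title[Euler limit with evaporation and condensation]{Hilbert expansion of the Boltzmann equation with evaporation and condensation in general smooth domains}
\author{Claude}
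\date{Autonomous unpublished manuscript}

\begin{abstract}
When a gas evaporates from a wall or condenses on it, the Knudsen layer is nonlinear and its amplitude does not tend to zero with the Knudsen number. In the formal theory of Sone and Aoki, this layer selects the boundary conditions of the compressible Euler equations. We justify the theory for the hard sphere Boltzmann equation with prescribed incoming data and well-prepared initial data, in an arbitrary smooth bounded domain of $\R^3$, convex or not. The Euler flow may have any size and any life-span, and its normal velocity may be subsonic or supersonic. The layer has to be smaller than a constant which depends only on the range of the Euler flow. On a curved wall the correctors of the layer are singular at grazing velocities. We therefore stop the expansion early, estimate its error in $L^1$, remove the singular part of the error by finitely many Picard iterations, and control the remainder by a modified relative entropy.
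\end{abstract}

\keywords{Boltzmann equation, compressible Euler equations, hydrodynamic limit, Hilbert expansion, nonlinear Knudsen layer, evaporation and condensation}
\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction and Main Results}

\subsection{Introduction}
The compressible Euler equations govern the leading term of Hilbert's expansion of the Boltzmann equation. For smooth flows without boundaries, the limit was proved by Nishida \cite{Nishida} and Caflisch \cite{Caflisch}, and later by Guo, Jang and Jiang \cite{GJJ} with the $L^2$-$L^\infty$ method of \cite{Guo}. One-dimensional flows with weak shocks are treated in \cite{Yu,HWWY,CKK}.

In the presence of a wall, Guo, Huang and Wang \cite{GHW} justified the expansion for hard spheres with specular reflection in a half-space. Ouyang and Wang \cite{OW}, whose paper is the starting point of this one, extended the result to soft potentials. Maxwell and diffuse reflection in a half-space are studied in \cite{JLT1,JLT2}. Huang, Ouyang and Wang \cite{HOW} treated specular reflection in a two-dimensional disk, using a geometric correction of the Knudsen layer as in \cite{WG,Wu}. See also \cite{DL} for the Navier--Stokes approximation with diffuse reflection. In all these works the wall is impermeable. The Knudsen layers solve linear equations, and they disappear in the limit.

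A wall which emits and absorbs gas behaves differently. By the formal analysis of Sone and Aoki \cite{AS,Sone}, the leading term contains a nonlinear Knudsen layer, and the Euler boundary conditions are the conditions under which this layer exists. This is a principal motivation for the theory of half-space problems, surveyed in \cite{BGS}. The linearized problem was solved in \cite{BCN,CGS}, and nonlinear layers of small amplitude were constructed in \cite{UYY,Golse,LY2,BG}. These results concern the layer alone. Fluid limits with such layers are known for the Broadwell model \cite{LX}, and there is a parallel theory for viscous perturbations of hyperbolic systems \cite{GS,GG,MZ}. For the Boltzmann equation we know of no justification, even at a flat wall. The present paper gives one in general three-dimensional domains.

\smallskip

Let $\Omega\subset\R^3$ be a bounded domain with $C^\infty$ boundary and \emph{inward} unit normal $n$. We write $\xi=v\cdot n$ and $D=\pa_t+v\cdot\nabla_x$, and consider
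\begin{equation}\label{BE}
\ep DF=Q(F,F)\ \text{ in }\Omega\times\R^3,\qquad F=F_b\ \text{ on }\gamma_-=\{x\in\pa\Omega,\ \xi>0\}.
\end{equation}
Here $\ep$ is the Knudsen number and $F_b$ is independent of $\ep$. The hard sphere operator is taken in the symmetric form
\begin{gather*}
Q(f,g)=Q_+(f,g)-\tfrac12\big(\nu[f]g+\nu[g]f\big),\qquad \nu[f]=\int_{\R^3}|v-v_*|f(v_*)\,dv_*,\\
Q_+(f,g)=\frac1{4\pi}\int_{\R^3}\int_{\mathbb S^2}|v-v_*|f(v')g(v_*')\,d\omega dv_*,\qquad
v',v_*'=\frac{v+v_*}2\pm\frac{|v-v_*|}2\,\omega .
\end{gather*}
A \emph{state} is a triple $U=(\rho,u,T)$ with $\rho,T>0$ and $u\in\R^3$. Its Maxwellian is
\[
M_U=\rho(2\pi T)^{-3/2}e^{-|v-u|^2/(2T)}.
\]
An interface with the condensed phase corresponds to $F_b=M_{(\rho_w,u_w,T_w)}$ with $u_w\cdot n=0$.

\subsection{Asymptotic expansion}

\subsubsection{Interior expansion}
For $M=M_U$ put $\FL f=-2Q(M,f)$ and $\langle f,g\rangle=\int fgM^{-1}dv$. The kernel of $\FL$ is $\cN=\mathrm{span}\{M,v_iM,|v|^2M\}$. Let $\FP$ be the orthogonal projection onto $\cN$, and $f^\perp=f-\FP f$. Inserting $M+\ep F_1+\ep^2F_2$ into \eqref{BE} gives
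\begin{equation}\label{int}
\FL F_1=-DM,\qquad \FL F_2=Q(F_1,F_1)-DF_1 .
\end{equation}
The solvability condition $\FP DM=0$ is the Euler system
\begin{equation}\label{Euler}
\begin{cases}
\pa_t\rho+\mathrm{div}(\rho u)=0,\\
\pa_t(\rho u)+\mathrm{div}(\rho u\otimes u)+\nabla(\rho T)=0,\\
\pa_t[\rho(|u|^2+3T)]+\mathrm{div}[\rho u(|u|^2+5T)]=0 .
\end{cases}
\end{equation}
The operator $\FP\xi\FP$ on $\cN$ has the eigenvalues $u\cdot n$ (three times) and $u\cdot n\pm\sqrt{5T/3}$. We write $\cN=\cN_+\oplus\cN_-$ for the splitting into nonnegative and negative eigenvalues. The state is \emph{non-characteristic} if no eigenvalue vanishes. Then $\dim\cN_+$ equals $5$ for supersonic evaporation, $4$ for subsonic evaporation, $1$ for subsonic condensation and $0$ for supersonic condensation.

\subsubsection{Knudsen boundary layer expansion}
Fix a small $d_0>0$. Let $d(x)$ be a smooth function with $|\nabla d|\le1$ which equals $\mathrm{dist}(x,\pa\Omega)$ where this distance is at most $2d_0$, and is at least $2d_0$ elsewhere. Let $\pi(x)$ be the nearest boundary point and $z=d(x)/\ep$. Near a point $p=(t,y)$ of $\Sigma=[0,\tau]\times\pa\Omega$, the leading term is $M+B_p(z,v)$. With $M$ and $F_b$ evaluated at $p$, the layer solves
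\begin{equation}\label{KL}
\begin{cases}
\xi\pa_zB=2Q(M,B)+Q(B,B),\qquad z>0,\\
B(0,v)=F_b-M\ \text{ for }\xi>0,\qquad B\to0\ \text{ as }z\to\infty .
\end{cases}
\end{equation}
We fix the exponents $\beta_0=0.99$, $\beta_1=0.98$, $\beta_2=0.97$ and $\beta_3=0.96$.

\begin{definition}
Given $n$, the pair $(F_b,U)$ is \emph{$(\delta,A,\sigma)$-admissible} if \eqref{KL} has a solution with
\begin{equation}\label{adm}
|B(z,v)|\le\min\Big\{\frac{\delta}{1+z},\ Ae^{-\sigma z}\Big\}M_U^{\beta_0}.
\end{equation}
\end{definition}

Admissibility of $(F_b(p),U(p))$ is the boundary condition for \eqref{Euler}. Only $\delta$ will have to be small.

\subsection{Hilbert expansion}
Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$, and put $\vartheta=1-\chi(d/d_0)$. Our approximate solution $F_a$, constructed in Proposition \ref{prop:app}, is a modification of
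\begin{equation}\label{exp}
M+\ep F_1+\ep^2F_2+\vartheta\,(B+\ep B_1)\big(t,\pi(x),z,v\big).
\end{equation}
For a compact set $\cK$ of states, fix $\mu=e^{-a|v|^2}$ with $a>0$ and $M_U^{1/20}\le C\mu$ for $U\in\cK$. Set
\[
W=M^{\beta_3}+\ep^{10}\mu .
\]

\begin{theorem}\label{thm:main}
For every compact set $\cK$ of states there is $\delta>0$ with the following property. Let $\Omega$ and $\tau>0$ be arbitrary, and let $U\in C^\infty([0,\tau]\times\overline\Omega;\cK)$ be a solution of \eqref{Euler} which is non-characteristic on $\Sigma$. Let $F_b\ge0$ be smooth on $\Sigma\times\R^3$, with $|\pa_{p,v}^\alpha F_b|\le C_\alpha M^{\beta_0}$ for all $\alpha$. Assume that, for some $A,\sigma>0$, the pair $(F_b(p),U(p))$ is $(\delta,A,\sigma)$-admissible at every $p\in\Sigma$.

Fix $t_0\in[0,\tau)$ and $R>0$. If $\ep$ is small enough and
\begin{equation}\label{data}
\big\|M^{-1/2}(F_0-F_a)(t_0)\big\|_{L^2_{x,v}}+\ep^{3/2}\big\|M^{-\beta_3}(F_0-F_a)(t_0)\big\|_{L^\infty_{x,v}}\le R\ep^{7/4},
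\end{equation}
then \eqref{BE} has a unique solution $F^\ep$ on $[t_0,\tau]$ such that $F^\ep(t_0)=F_0$ and
\begin{equation}\label{rem}
\sup_t\Big\{\|F^\ep-F_a\|_{L^2_{x,v}}+\ep^{3/2}\|W^{-1}(F^\ep-F_a)\|_{L^\infty_{x,v}}\Big\}\le C\ep^{7/4}.
\end{equation}
It satisfies
\begin{equation}\label{conv}
\sup_t\|F^\ep-M-\vartheta B\|_{L^2_{x,v}}\le C\ep,\qquad
|F^\ep-M|\le C\big(e^{-c\,d(x)/\ep}+\ep^{1/4}\big)\mu ,
\end{equation}
and $F^\ep\ge0$ if $F_0\ge0$. The nonnegative datum $F_0=\max\{F_a(t_0),0\}$ satisfies \eqref{data}, for some $R$, whenever $t_0>0$. The same is true for $t_0=0$ if $B$ vanishes at $t=0$.
\end{theorem}

In particular $F^\ep\to M$ in $L^2$ at the rate $\ep^{1/2}$, and this rate is sharp at every time at which $B\not\equiv0$. The next theorem shows that admissibility imposes the right number of conditions on the Euler flow, and that these conditions are dissipative.

\begin{theorem}\label{thm:bc}
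Let $\cK$ and $\delta$ be as above, and fix a unit vector $n$.

{\rm(i)} Let $U^*$ be a non-characteristic state in the interior of $\cK$. Suppose that $(F_b^*,U^*)$ is $(\delta/2,A^*,\sigma^*)$-admissible, with a layer satisfying also $|B^*|\le Ce^{-\sigma^*z}M_{U^*}^{\beta'}$, where $\beta_0<\beta<\beta'\le1$. For instance, $F_b^*=M_{U^*}$ and $B^*=0$. Then for $F_b$ close to $F_b^*$ in $M_{U^*}^\beta L^\infty$, there is a smooth manifold $\mathcal C(F_b)$ of states near $U^*$, of codimension $\dim\cN_+$. It depends smoothly on $F_b$, and $U^*\in\mathcal C(F_b^*)$. All its points are $(\delta,A,\sigma)$-admissible for $F_b$, with fixed $A$ and $\sigma$. Each nonzero tangent vector, regarded as an element $\dot M$ of $\cN$, satisfies $\langle\xi\dot M,\dot M\rangle<0$.

{\rm(ii)} There are $s_0>0$ and smooth positive functions $h_1,h_2$ on $[-s_0,s_0]$, equal to $1$ at $0$, with the following property. If $U\in\cK$, $s=u\cdot n/\sqrt T\in[-s_0,s_0]$ and
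\begin{equation}\label{sone}
\rho_w=\rho\,h_1(s),\qquad T_w=T\,h_2(s),\qquad u_w=u-(u\cdot n)n,
\end{equation}
then $(M_{(\rho_w,u_w,T_w)},U)$ has a layer which obeys the bounds required of $B^*$ in {\rm(i)}, with fixed constants.
\end{theorem}

For evaporation ($s>0$), the four relations \eqref{sone} are the boundary conditions predicted in \cite{AS,Sone}. For condensation ($s<0$), part (i) extends the curve \eqref{sone} to a hypersurface, which is one boundary condition.

\begin{corollary}\label{cor}
Let $U$ be a smooth solution of \eqref{Euler} on $[0,\tau]\times\overline\Omega$ with values in the interior of $\cK$. Assume that $0<|s|<s_0$ and \eqref{sone} hold on $\Sigma$. Then for small $\ep$, problem \eqref{BE} with $F_b=M_{(\rho_w,u_w,T_w)}$ has nonnegative solutions on $[0,\tau]$ which satisfy \eqref{conv}.
\end{corollary}

An example is a slow radial flow from an evaporating sphere to a concentric condensing sphere.

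\begin{remark}
The constant $\delta$ does not depend on $\ep$, $\Omega$, $\tau$, or the derivatives of $U$. Nor does it depend on the distance of the characteristic speeds from zero. This is needed in Corollary \ref{cor}, where the layer and the speed $u\cdot n$ have the same size. There is no restriction on $\max T/\min T$ of the kind used in \cite{GJJ,GHW,OW}.
\end{remark}

\begin{remark}
We do not treat large layers, characteristic boundary points, ill-prepared data, or other collision kernels. For large layers one expects a spectral hypothesis to be needed, as in the viscous theory \cite{MZ}.
\end{remark}

We now describe the main points of the proof.

The layer produces the term $\ep^{-1}Q(B,f)$ in the equation of the remainder $f$. This term involves $\FP f$, which collisions do not dissipate. However, $\FP f$ is determined, up to $f^\perp$, by the values of $f$ for $|v|\le1$, and for such velocities the transport equation yields a Hardy inequality at the wall. This explains the factor $(1+z)^{-1}$ in \eqref{adm}. It is a kinetic version of an argument used for viscous layers in \cite{GS,GG}.

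On a curved wall, the equation of $B_1$ contains the tangential derivative of $B$ at fixed $v$. Since $B(0,\cdot)$ may jump at $\xi=0$, this derivative behaves like $(z+|\xi|)^{-1}$. At the next order one would meet the non-integrable singularity $(z+|\xi|)^{-2}$. We regularize $B_1$ and obtain an error of order $\ep^{7/4}$, but only in $L^1_{z,v}$. A fixed number of Picard iterations along the true characteristics then turns this into a pointwise bound of the same order. Removing singular parts by such iterations is an idea of Liu and Yu \cite{LY1}. No convexity is used.

Finally, the quadratic energy of \cite{GJJ} requires $\|f\|_{L^\infty}\lesssim\ep^{1/2}$, whereas our accuracy gives only $\ep^{-3/2}\ep^{7/4}=\ep^{1/4}$. In the spirit of \cite{Yau}, we use instead the entropy of $M+f$ relative to $M$, after cutting off large velocities. The nonlinear term then has a sign.

\smallskip

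Section \ref{sec2} contains the estimates on the collision and transport operators. In Section \ref{sec3} we study the half-space problem, prove Theorem \ref{thm:bc}, and estimate the layers along the boundary. In Section \ref{sec4} we construct $F_a$ and prove Theorem \ref{thm:main} and Corollary \ref{cor}.

\medskip

\noindent{\bf Notations.} Constants $C_0,c_0$ depend only on $\cK$ and on exponents. Constants $C,c$ may depend on all the data, but not on $\ep$ or on the parameter $\eta$ introduced below. We write $\lv=(1+|v|^2)^{1/2}$, $|f|_2^2=\langle f,f\rangle$, $|f|_\nu^2=\langle\lv f,f\rangle$ and $f_-=\max\{-f,0\}$. We fix $\nu_0>0$ with $\nu[M_U]\ge4\nu_0\lv$ for $U\in\cK$. Solutions are mild, that is, absolutely continuous along almost every characteristic.

\section{Some Estimates for the Collision and Transport Operators}\label{sec2}

\subsection{Preliminaries}
Let $M=M_U$ with $U\in\cK$. For $f=M\phi$ put $\Delta\phi=\phi(v')+\phi(v_*')-\phi(v)-\phi(v_*)$. It is classical \cite{Glassey} that $\FL-\nu[M]$ is compact on $L^2(M^{-1}dv)$ and that
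\begin{equation}\label{gap}
c_0|f^\perp|_\nu^2\le\langle\FL f,f\rangle=\frac1{16\pi}\iiint|v-v_*|M(v)M(v_*)(\Delta\phi)^2\le C_0|f^\perp|_\nu^2 .
\end{equation}
All norms on $\cN$ are equivalent, so that for every unit vector $n$
\begin{equation}\label{fin}
|f|_\nu^2\le C_0\int_{|v|\le1}\xi^2f^2\,dv+C_0|f^\perp|_\nu^2 .
\end{equation}
Let $K$ be the integral operator with kernel
\[
k(v,w)=|v-w|^{-1}\exp\{-c_0|v-w|^2-c_0(v\cdot\theta)^2\},\qquad \theta=\frac{v-w}{|v-w|}.
\]
It is bounded on every $L^q$. Polar coordinates give $\int k(v,w)dw\le C_0\lv^{-1}$, and therefore
\begin{equation}\label{tail}
\|K(\mathbf 1_{|w|>V}h)\|_{L^\infty}\le C_0V^{-1}\|h\|_{L^\infty}.
\end{equation}
We use Grad's estimate in the following form.

\begin{lemma}\label{lem:ker}
Let $0<\beta<\beta'\le1$ and $|F|\le M^{\beta'}$. If $c_0$ is small, then for $h\ge0$
\[
Q_+(|F|,M^\beta h)+|F|\,\nu[M^\beta h]\le C_0M^\beta Kh .
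\]
\end{lemma}

\begin{proof}
After a translation and a dilation, $M^{\beta'}$ is a multiple of $G=e^{-|v|^2}$. Carleman's representation gives $Q_+(G,g)(v)=\int|v-w|^{-1}e^{-(v\cdot\theta)^2}g(w)dw$. Put $b=\beta/\beta'$. Since $|v|^2-|w|^2=(v\cdot\theta)^2-(w\cdot\theta)^2$, the kernel of $h\mapsto G^{-b}Q_+(G,G^bh)$ is
\[
|v-w|^{-1}\exp\{-(1-b)(v\cdot\theta)^2-b(w\cdot\theta)^2\}.
\]
This is at most $C_0k$, because $v\cdot\theta-w\cdot\theta=|v-w|$. The kernel $|v-w|G(v)^{1-b}G(w)^b$ of the second term is also at most $C_0k$.
\end{proof}

The conclusion is linear in the weight $M^\beta$, so it also holds for sums of such weights. We write $2Q(F,f)=\mathsf K_Ff-\nu[F]f$, where $\mathsf K_Ff=2Q_+(F,f)-\nu[f]F$ is controlled by the lemma. Taking $\beta=1/2$ and using $\FP Q=0$, we obtain for $|F|\le M^{3/4}$
\begin{equation}\label{tri}
|\langle Q(F,f),g\rangle|\le C_0|f|_\nu|g^\perp|_\nu,\qquad \|Q(F,f)\|_{L^2(|v|\le1)}\le C_0|f|_\nu .
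\end{equation}
Moreover $Q_+(G,G)=\nu[G]G$ for every Gaussian $G$. Hence, for $\mathsf w=M^\beta$, $\mu$ or $W$,
\begin{equation}\label{bil}
|f|,|g|\le\mathsf w\quad\Longrightarrow\quad |Q_+(f,g)|+|Q(f,g)|\le C_0\lv\mathsf w .
\end{equation}
For $W$ one bounds the cross terms by using $M^{\beta_3}\le C_0\mu$.

\subsection{Estimates for the iterated transport operator}
For functions of $(X,v)\in\R^4\times\R^3$ define
\[
\cT h(X,v)=\int_0^\infty e^{-\nu_0\lv s}\,h\big(X-s(1,v),v\big)\,ds .
\]
In Section \ref{sec4} we take $X=(t,x)/\ep$. In Section \ref{sec3} the functions depend on one coordinate $z$ of $X$. They are always extended by zero outside their domain, so $\cT$ dominates the Duhamel integrals whatever the shape of the domain.

Call $m(X)>0$ \emph{slow} if $\log m$ is $\nu_0/4$-Lipschitz. Sums of slow functions are slow, and $(1+z)^{\pm1}$ are comparable to slow functions. We write $[h]_q\le m$ if, for every $X$, the $L^q$ norm of $h$ on $\{|X'-X|\le1\}\times\R^3$ is at most $m(X)$. The next two lemmas are a variant of the iteration of \cite{Vidav,Guo}.

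\begin{lemma}\label{lem:smooth}
Let $1\le q\le\infty$, let $m$ be slow, and let $[h]_q\le m$. Then
\[
[\cT(\lv h)]_q\le C_0m,\qquad [Kh]_q\le C_0m,\qquad |(\cT K)^{10}h|\le C_0m .
\]
\end{lemma}

\begin{proof}
The operators $\cT\lv$ and $K$ are bounded on $L^q(\R^4\times\R^3)$. The operator $K\cT K$ is a convolution in $X=(s,x)$, with kernel at most
\[
\mathbf 1_{s>0}\,s^{-3}e^{-\nu_0s}k_0(v-x/s)\,k_0(x/s-w),\qquad k_0(v)=|v|^{-1}e^{-c_0|v|^2}.
\]
The integral of its $b$-th power over $(s,x,v)$, or over $(s,x,w)$, is $\|k_0\|_{L^b}^{2b}\int_0^\infty s^{3-3b}e^{-b\nu_0s}ds$. This is finite for $1\le b\le5/4$. By Young's inequality, $K\cT K$ maps $L^q$ to $L^r$ when $0\le1/q-1/r\le1/5$. Five such steps show that $(\cT K)^{10}$ maps $L^q$ to $L^\infty$.

Since $|s(1,v)|=s\lv$, conjugation by the weight $e^{-\nu_0|X-X_0|/2}$ at worst replaces $\nu_0$ by $\nu_0/2$ in $\cT$. The weighted $L^q$ norm of $h$ is at most $C_0m(X_0)$. As $X_0$ is arbitrary, the lemma follows.
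\end{proof}

\begin{lemma}\label{lem:2inf}
Let $m$ be slow and $0\le h\le C_1\cT Kh+m$. There are $V$ and $C$, depending only on $C_1$, $\nu_0$ and $k$, such that $h\le Cm$ in each of the following cases:

{\rm(a)} $[h]_q\le m$ for some $q\ge1$;

{\rm(b)} $h/m$ is bounded and $[\mathbf 1_{|v|\le V}h]_2\le m$.
\end{lemma}

\begin{proof}
Iteration gives $h\le C_1^{10}(\cT K)^{10}h+Cm$, which proves (a). In case (b), split $h$ at $|v|=V$. By \eqref{tail} and Lemma \ref{lem:smooth}, $\sup h/m\le CV^{-1}\sup h/m+C$. Take $V$ large.
\end{proof}

\section{The Steady Boltzmann Equation in Half-space}\label{sec3}

Fix $n$ and $U\in\cK$. For a given function $B(z,v)$ we study
\begin{equation}\label{lin}
\begin{cases}
\cL_Bf:=\xi\pa_zf-2Q(M+B,f)=g,\qquad z>0,\\
f(0,v)=f_b\ \text{ for }\xi>0,\qquad f=\tilde f+f_\infty ,
\end{cases}
\end{equation}
where the \emph{far field} $f_\infty$ belongs to $\cN$ and $\tilde f$ decays. The norms are
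\[
\|f\|_{q,\sigma,\beta}=\|e^{\sigma z}M^{-\beta}f\|_{L^q(\R_+\times\R^3)},\qquad
|f_b|_{q,\beta}=\|\xi^{1/q}M^{-\beta}f_b\|_{L^q(\xi>0)} .
\]
Let $\mathcal X_{\sigma,\beta}$ be the Banach space with norm $\|f\|_{\infty,\sigma,\beta}+\|\lv^{-1}\xi\pa_zf\|_{\infty,\sigma,\beta}$.

\begin{theorem}\label{thm:lin}
There are $\delta_1=\delta_1(\cK)>0$ and $\sigma_1=\sigma_1(U)>0$ such that the following holds. Let $3/4<\beta<\beta'\le1$, $0<\sigma<\min\{\sigma',\sigma_1\}$, and
\[
|B|\le\delta_1(1+z)^{-1}M^{3/4},\qquad |B|\le Ae^{-\sigma'z}M^{\beta'} .
\]

{\rm(i)} If $N=\|\lv^{-1}g\|_{\infty,\sigma,\beta}+|f_b|_{\infty,\beta}$ is finite, then \eqref{lin} has a unique solution with $\tilde f\in\mathcal X_{\sigma,\beta}$ and $f_\infty\in\cN_+$. It satisfies $\|\tilde f\|_{\mathcal X_{\sigma,\beta}}+|f_\infty|_2\le CN$.

{\rm(ii)} Let $1\le q<\infty$, $0<\sigma''<\sigma$ and $3/4<\beta''<\beta$. For data of finite norm there is a unique solution with $f_\infty\in\cN_+$ and
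\[
\|\tilde f\|_{q,\sigma'',\beta''}+|f_\infty|_2\le C\big(\|g\|_{q,\sigma,\beta}+|f_b|_{q,\beta}\big).
\]
Uniqueness holds among all solutions for which the left side is finite.

{\rm(iii)} The far fields of the solutions with $g=0$ and $f_b=0$ form a subspace $\cV\subset\cN$ which is a graph over $\cN_-$. The form $\langle\xi f,f\rangle$ is negative definite on $\cV$.

The constants depend on $B$ only through $A$, $\sigma'$ and $\beta'$. They and $\sigma_1$ can be chosen locally uniformly on the set of non-characteristic states.
\end{theorem}

\subsection{Proof of Theorem \ref{thm:lin}}
We use the following result of Coron, Golse and Sulem \cite{CGS}, which is due to \cite{BCN} when $u\cdot n=0$.

\emph{For every Maxwellian there is $\sigma_1>0$ such that, if $B=0$, $g=0$ and $|\mathbf 1_{\xi>0}f_b|_\nu<\infty$, then \eqref{lin} has a solution with $f_\infty\in\cN_+$ and $\int_0^\infty e^{2\sigma_1z}|\tilde f|_2^2\,dz<\infty$.}

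We may assume $\sigma_1\le\nu_0/4$. Put $\varpi=(1+z)^{-1}$.

\smallskip
\noindent{\it Step 1. Energy estimate.} Let $f$ solve \eqref{lin} with $\tilde f\in\mathcal X_{\sigma,\beta}$ and any $f_\infty\in\cN$. Put $b_\pm=\int_{\pm\xi>0}|\xi|f(0)^2M^{-1}dv$. By \eqref{gap} and \eqref{tri},
\begin{equation}\label{en1}
\langle\xi f_\infty,f_\infty\rangle+b_-+c_0\int|f^\perp|_\nu^2dz\le b_++C_0\delta_1^2\int\varpi^2|f|_\nu^2dz+2\int|g|_2|f|_2\,dz .
\end{equation}
Apply Hardy's inequality $\int\varpi^2\varphi^2dz\le2\varphi(0)^2+4\int(\pa_z\varphi)^2dz$ to $\varphi=\xi f$, for $|v|\le1$. The equation gives
\[
\|\xi\pa_zf\|_{L^2(|v|\le1)}\le C_0\big(|f^\perp|_\nu+\delta_1\varpi|f|_\nu+|g|_2\big).
\]
So by \eqref{fin}, for small $\delta_1$,
\begin{equation}\label{en2}
\int\varpi^2|f|_\nu^2dz\le C_0\Big(b_++b_-+\int|f^\perp|_\nu^2dz+\int|g|_2^2dz\Big).
\end{equation}
Add a small multiple of \eqref{en2} to \eqref{en1}, and then decrease $\delta_1$. We get
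\begin{equation}\label{en3}
\langle\xi f_\infty,f_\infty\rangle+c_0\int\varpi^2|f|_\nu^2dz\le C_0b_++C_0\int(1+z)^2|g|_2^2dz .
\end{equation}
The first term is nonnegative if $f_\infty\in\cN_+$. This proves uniqueness in (i).

\smallskip
\noindent{\it Step 2. Pointwise estimate.} Let $m(z)$ be slow. Suppose that $\cL_Bf=g$, with
\[
|g|\le m\lv M^\beta,\qquad |f_b|\le m(0)M^\beta,\qquad \int_z^{z+1}|f|_2^2\le m(z)^2 .
\]
We claim that $|f|\le CmM^\beta$. For small $\delta_1$ we have $\nu[M+B]\ge\nu_0\lv$. Let $h=|f|/(M^\beta+\kappa M^{1/2})$ with $\kappa>0$. Duhamel's formula and Lemma \ref{lem:ker} give $h\le C\cT Kh+Cm$, with $C$ independent of $\kappa$. By Lemma \ref{lem:2inf}(a), $h/m$ is bounded. By (b), the bound is independent of $\kappa$. Let $\kappa\to0$. For $B=0$ the same argument applies on the whole line.

\smallskip
\noindent{\it Step 3. The case $B=0$.} We first show that $(\lambda\xi+\FL)^{-1}$ exists and is uniformly bounded on $L^2(M^{-1}dv)$ in the strip $-2\sigma\le\mathrm{Re}\,\lambda\le-\sigma/2$, provided $\sigma_1$ is small. The operator is a compact perturbation of the invertible multiplier $\lambda\xi+\nu[M]$, so an a priori estimate suffices.

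Let $(\lambda\xi+\FL)f=g$. Subtracting $\lambda^{-1}\xi a$ from $f$, where $a\in\cN$ solves $\FP(\xi^2a)=\FP g$, we may assume $\FP g=0$. Then $\FP(\xi f)=0$. Write $f=f_0+f_1$, where $f_0$ is the orthogonal projection of $f$ onto the kernel of $\FP\xi\FP$ in $\cN$. Then $\FP(\xi f_1)=0$, so $|f_1|_\nu\le C|f^\perp|_\nu$, and $\langle\xi f,f\rangle=\langle\xi f_1,f_1\rangle$. Take the Hermitian product of the equation with $f$. Its real part gives $|f_1|_\nu\le C|g|_2$ when $\sigma_1$ is small. The product with $\xi f_0$ then gives $|\lambda||f_0|_2\le C(1+|\lambda|)|g|_2$. This proves the bound.

Now let $N\le1$ and $g_j=\mathbf 1_{[j,j+1)}(z)g$ for $j\ge0$. The Fourier--Laplace transform gives a solution $f_j$ of $\cL_0f_j=g_j$ on $\R$. Using both edges of the strip, its $L^2$ norm on $[z,z+1]$ is at most
\[
Ce^{-\sigma j}\min\{e^{-2\sigma(z-j)},e^{-\sigma(z-j)/2}\}.
\]
The sum over $j$ is at most $Ce^{-\sigma z}$. By Step 2, $|\sum f_j|\le Ce^{-\sigma z}M^\beta$. We correct the incoming datum by the result quoted above, and apply Step 2 to the decaying part of the correction. This proves (i) for $B=0$.

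\smallskip
\noindent{\it Step 4. General $B$.} By Steps 1 and 2, a solution with $f_\infty\in\cN_+$ satisfies $|f|\le CN(1+z)M^\beta$. Since $\sigma<\sigma'$, it follows that $\|\lv^{-1}Q(B,f)\|_{\infty,\sigma,\beta}\le CN$. Step 3 then gives the estimate in (i). The estimate holds uniformly for $\cL_{sB}$, $0\le s\le1$, so existence follows by the method of continuity.

Near a non-characteristic state, $\cN_+$ depends smoothly on $U$ and the bound in the strip is uniform. An isomorphism remains one under small perturbations, so the constants are locally uniform.

\smallskip
\noindent{\it Step 5. Proof of {\rm(ii)} and {\rm(iii)}.} Put $\mathsf F=M+B$. Let $f_0$ be the decaying solution of $(\xi\pa_z+\nu[\mathsf F])f_0=g$ with incoming datum $f_b$. Let $f_{j+1}$ solve the same equation with source $\mathsf K_{\mathsf F}f_j$ and zero datum. Direct integration bounds each $\|f_j\|_{q,\sigma,\beta}$ by the data, and Lemma \ref{lem:smooth} bounds $\|f_{10}\|_{\infty,\sigma,\beta}$. The function $f-\sum_{j\le10}f_j$ has to solve \eqref{lin} with source $\mathsf K_{\mathsf F}f_{10}$, so (i) applies. If the data vanish, then $\tilde f$ has the bounded source $2Q(B,f_\infty)$ and the bounded datum $-f_\infty$. Lemma \ref{lem:2inf}(a) then reduces uniqueness to (i).

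For $a\in\cN_-$, apply (i) to $f-a$, with source $2Q(B,a)$ and datum $-a$. This shows that $\cV$ is a graph over $\cN_-$. Negativity follows from \eqref{en3}. \qed

\subsection{Proof of Theorem \ref{thm:bc}}
We take $\delta$ small compared with $\delta_1$. For later use we include a parameter $\lambda$ close to $1$, and define
\[
\Psi(B,U;F_b,\lambda)=\Big(\xi\pa_zB-\lambda Q(2M_U+B,B),\ \big(B(0)+M_U-F_b\big)\big|_{\xi>0}\Big).
\]
We use the norms of Theorem \ref{thm:lin}(i), with the weight $M_{U^*}^\beta$ and with $\sigma<\min\{\sigma^*,\sigma_1\}$. By \eqref{bil}, and since $\beta<1$, the map $\Psi$ is smooth. At a zero with $\lambda=1$, its derivative in $(B,U)$ is
\[
(\dot B,\dot M)\longmapsto\big(\cL_B(\dot B+\dot M),\ (\dot B(0)+\dot M)|_{\xi>0}\big).
\]
Split $U-U^*=U_++U_-$ according to $\cN_+\oplus\cN_-$ at $U^*$. By Theorem \ref{thm:lin}(i) and the implicit function theorem, the zeros of $\Psi$ near $(B^*,U^*;F_b^*,1)$ form the graph of a smooth map
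\begin{equation}\label{ift}
(U_-,F_b,\lambda)\longmapsto(B,U_+).
\end{equation}
Setting $\lambda=1$ defines $\mathcal C(F_b)$. Its points satisfy \eqref{adm}, because $\beta>\beta_0$ and $B$ is close to $B^*$. Its tangent vectors are far fields of homogeneous solutions of \eqref{lin}, so Theorem \ref{thm:lin}(iii) completes the proof of (i).

The construction of \eqref{ift} did not require $U^*$ to be non-characteristic. Apply it to $U^*=(1,0,1)$, $F_b=M_{U^*}$ and $B^*=0$, with $\beta$ close to $1$. Here $\dim\cN_-=1$, so we obtain a smooth curve of states. By uniqueness and rotational symmetry, their velocities are parallel to $n$. The tangent vector at $U^*$ satisfies $\langle\xi\dot M,\dot M\rangle<0$. It is therefore not even in $\xi$, which means $\dot u\cdot n\ne0$. Hence $s$ is a parameter on the curve, and $|B|\le C|s|e^{-\sigma z}M_{U^*}^\beta$.

The equation $\xi\pa_zF=Q(F,F)$ is invariant under $F\mapsto aF(ab^3z,(v-u_w)/b)$, for $a,b>0$ and $u_w\cdot n=0$. These transformations preserve $s$, and they give (ii) when $s_0$ is small. \qed

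\subsection{Regularity along the boundary}
From now on the hypotheses of Theorem \ref{thm:main} are in force. Fix $\sigma_0\le\sigma$ with $0<\sigma_0\le\sigma_1(U(p))$ on $\Sigma$. All estimates in this subsection hold for every pair of exponents below $(\sigma_0,\beta_0)$, and the notation hides arbitrarily small losses in them. Thus polynomial factors in $(z,v)$ are harmless, and we write $\|\cdot\|_q$ for $\|\cdot\|_{q,\sigma,\beta}$. Lemma \ref{lem:ker} and bilinear interpolation give
\begin{equation}\label{hol}
\|Q(f,g)\|_r\le C\|f\|_q\|g\|_{q'},\qquad 1/r=1/q+1/q'\le1 .
\end{equation}
In \eqref{hol} only one of the two factors needs to decay in $z$.

A \emph{frame} is a smooth local map $p\mapsto O(p)\in SO(3)$ which sends the first basis vector to $n$. For a family $f=(f_p)_{p\in\Sigma}$ we write:
\begin{itemize}
\item $f=O_q(a)$ if, in every frame, each function $\pa_p^\alpha(z\pa_z)^j[f_p(z,O(p)w)]$ has norm $\|\cdot\|_q$ at most $C_{\alpha j}a$, the weight being rotated as well;
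\item $f=\mathrm{Lip}_q(a)$ if $\|f_{p'}-f_p\|_q\le Ca|p'-p|$ for $p'$ close enough to $p$. Here $v$ is \emph{not} rotated.
\end{itemize}
A family $\varphi_p(v)$ is called \emph{smooth} if all its $p$-derivatives, both at fixed $v$ and in frames, are $O(M^\beta)$ for every $\beta<\beta_0$. The families $M$ and $F_b$ are smooth.

\begin{lemma}\label{lem:frame}
{\rm(a)} $B$ and $\xi\pa_zB$ are $O_\infty(1)$.

{\rm(b)} Let $f_p$ solve \eqref{lin} at each $p$. Assume that $g=O_q(a)$, and that $f_b$ and the $\cN_-$ component of $f_\infty$ are smooth with bounds $Ca$. Then $\tilde f$ and $\xi\pa_z\tilde f$ are $O_q(a)$, and $f_\infty$ is smooth with bounds $Ca$. In particular $\cV_p$ depends smoothly on $p$.
\end{lemma}

\begin{proof}
Work in a frame near $p_0$. A prime denotes evaluation at $(p,\lambda z,O(p)w)$, and unprimed functions are taken at $(p,\lambda)=(p_0,1)$. Then $\Psi(B',U';F_b',\lambda)=0$, so
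\[
\cL_{(B+B')/2}(B'-B)=2Q(M'-M,B')+(\lambda-1)Q(2M'+B',B').
\]
By Theorem \ref{thm:lin}(i), $B'\to B$ in $\mathcal X_{\sigma,\beta}$ as $(p,\lambda)\to(p_0,1)$. Hence $B'$ is given by \eqref{ift}, and is smooth in $(p,\lambda)$. Since $\lambda\pa_\lambda$ acts as $z\pa_z$, this proves (a).

In (b) the equation becomes $w_1\pa_zf'-2\lambda Q(M'+B',f')=\lambda g'$. Its differential part is fixed, and by (a) the rest is smooth in $(p,\lambda)$. Express $f_\infty$ in smooth bases of $\cN_\pm$. The derivatives are then obtained one after another by applying Theorem \ref{thm:lin} and \eqref{hol} to difference quotients.
\end{proof}

Put $\varrho=z+|\xi|$. The following elementary facts, for $0<\eta\le1/2$, locate the singularity:
\begin{gather}
|\pa_zf|\le\varrho^{-1}\big(|z\pa_zf|+|\xi\pa_zf|\big),\label{dz}\\
\varrho^{-1}\in L^q\ \ (q<2),\qquad \|(\eta+\varrho)^{-1}\|_{L^{5/2}}\le C\eta^{-1/5},\qquad \|\mathbf 1_{z\le2\eta}\varrho^{-1}\|_{L^1}\le C\eta|\log\eta| .\label{rho}
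\end{gather}
The norms in \eqref{rho} carry any weight which decays exponentially in $(z,v)$. We fix
\[
q_1=20/11,\qquad q_2=5/2,\qquad r=20/19,\qquad\text{so that }1/r=1/q_1+1/q_2 .
\]

\begin{lemma}\label{lem:dB}
We have $B=\mathrm{Lip}_{q_1}(1)$. For a smooth vector field $e$ on $\Sigma$, the weak derivative $\pa_eB$ at fixed $v$ solves
\begin{equation}\label{dB}
\cL_B\,\pa_eB=-(v\cdot\pa_en)\pa_zB+2Q(\pa_eM,B),
\end{equation}
with incoming datum $\pa_e(F_b-M)$ and zero far field. Both $\pa_eB$ and $\xi\pa_z\pa_eB$ are $O_{q_1}(1)$.
\end{lemma}

\begin{proof}
By \eqref{dz}, \eqref{rho} and Lemma \ref{lem:frame}(a), $\pa_zB=O_{q_1}(1)$. Let a prime now denote evaluation at $p'$. Then
\[
\cL_{(B+B')/2}(B'-B)=v\cdot(n-n')\,\pa_zB'+2Q(M'-M,B').
\]
The incoming datum of $B'-B$ is $O(|p'-p|)$ outside the wedge $\{v\cdot n>0\ge v\cdot n'\}$. On the wedge it is bounded and $|\xi|\le C|v||p'-p|$. So the wedge contributes $O(|p'-p|^{2/q_1})=o(|p'-p|)$ to the norm $|\cdot|_{q_1,\beta}$. Theorem \ref{thm:lin}(ii) gives the Lipschitz bound.

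Now move $Q(B'-B,B'-B)$ to the right side, so that the operator is $\cL_B$. This term is $o(|p'-p|)$ in $\|\cdot\|_1$ by \eqref{hol}, since $B'-B$ is bounded and hence tends to zero in every $\|\cdot\|_q$ with $q<\infty$. The solution operator is weakly continuous. So the difference quotients converge weakly to the solution of \eqref{dB}. The last assertion follows from Lemma \ref{lem:frame}(b).
\end{proof}

We have no such bound on second derivatives at fixed $v$, and we use a regularization in its place. A family $(f^\eta)_{0\le\eta\le1/2}$ is called \emph{controlled} if $f^\eta=O_{q_1}(1)$ and, for $\eta>0$,
\begin{equation}\label{ctrl}
f^\eta=O_\infty(\eta^{-1}),\quad f^\eta=O_{q_2}(\eta^{-1/5}),\quad f^\eta=\mathrm{Lip}_r(\eta^{-1/5}),\quad f^\eta-f^0=O_1(\eta|\log\eta|).
\end{equation}

\begin{lemma}\label{lem:ctrl}
Let $f^\eta$ solve \eqref{lin} with a controlled source $g^\eta$. Let $f_b$ and the $\cN_-$ component of $f_\infty^\eta$ be smooth and independent of $\eta$. Then $\tilde f^\eta$ is controlled, $f_\infty^\eta$ is smooth uniformly in $\eta$, and $|f^\eta_\infty-f^0_\infty|_2\le C\eta|\log\eta|$.
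\end{lemma}

\begin{proof}
Everything except the Lipschitz bound follows from Lemma \ref{lem:frame}(b). With \eqref{dz}, that lemma also gives $\|\pa_z\tilde f^\eta\|_r\le C\eta^{-1/5}$. Put $\tilde g=g^\eta+2Q(B,f^\eta_\infty)$, which is $\mathrm{Lip}_r(\eta^{-1/5})$. Omitting $\eta$, we have
\[
\cL_B(\tilde f'-\tilde f)=\tilde g'-\tilde g+v\cdot(n-n')\,\pa_z\tilde f'+2Q(M'-M+B'-B,\tilde f').
\]
By \eqref{hol} and Lemma \ref{lem:dB}, the right side is at most $C\eta^{-1/5}|p'-p|$ in $\|\cdot\|_r$. The incoming datum has norm at most $C|p'-p|+C\eta^{-1}|p'-p|^{2/r}$, where the second term comes from the wedge. This is at most $C|p'-p|$ when $|p'-p|\le\eta^2$. Apply Theorem \ref{thm:lin}(ii).
\end{proof}

\begin{lemma}\label{lem:J}
There is a controlled family $J^\eta$ with $J^0=\pa_tB+(v-\xi n)\cdot\nabla_yB$.
\end{lemma}

\begin{proof}
Put $\chi_\eta=\chi(z/\eta)$ and $\chi_0=1$. We claim that $\chi_\eta\pa_zB$ is controlled. Since $\chi_\eta\varrho^{-1}\le2(\eta+\varrho)^{-1}$, all bounds except the Lipschitz one follow from \eqref{dz}, \eqref{rho} and Lemma \ref{lem:frame}(a). For the Lipschitz bound, apply \eqref{dz} to $\pa_eB$. Lemma \ref{lem:dB} and H\"older's inequality give $\|\chi_\eta\pa_z\pa_eB\|_r\le C\eta^{-1/5}$, and we integrate along curves in $\Sigma$.

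Replace $\pa_zB$ by $\chi_\eta\pa_zB$ in \eqref{dB}, keep the incoming datum, and let $J_e^\eta$ be the decaying part of the solution with far field in $\cN_+$. It is controlled by Lemma \ref{lem:ctrl}, and $J_e^0=\pa_eB$. Take $J^\eta=J^\eta_{e_0}+\sum_iv_iJ^\eta_{e_i}$, where $e_0=\pa_t$ and $e_i$ is the tangential part of the $i$-th basis vector.
\end{proof}

\section{Hilbert Expansion with a Nonlinear Knudsen Layer}\label{sec4}

\subsection{Construction of the approximate solution}
Recall that $z=d(x)/\ep$ and $\varpi=(1+z)^{-1}$.

\begin{proposition}\label{prop:app}
If $\delta=\delta(\cK)$ and $\ep$ are small, there is a function $F_a$ on $[0,\tau]\times\Omega\times\R^3$ such that, with $R_a=\ep DF_a-Q(F_a,F_a)$,
\begin{gather}
|F_a-M|\le\big(\min\{C_0\delta\varpi,\,Ce^{-cz}\}+C\ep\big)M^{\beta_1},\label{a1}\\
|R_a|\le C(\ep^{7/4}e^{-cz}+\ep^3)M^{\beta_2},\qquad |F_a-F_b|\le C\ep^3M^{\beta_2}\ \text{ on }\gamma_-,\label{a2}\\
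\sup_t\|F_a-M-\vartheta B\|_{L^2_{x,v}}\le C\ep,\label{a3}\\
(F_a)_-\le C(\ep^{7/4}+e^{-ct/\ep})M^{\beta_2}.\label{a4}
\end{gather}
If $B$ vanishes at $t=0$, then $(F_a(0))_-\le C\ep^2M^{\beta_3}$.
\end{proposition}

\begin{proof}
{\it Step 1. The terms of the expansion.} For $3/4<\beta<1$, the inverse of $\FL$ on $\cN^\perp$ maps $\lv M^\beta L^\infty$ to $M^\beta L^\infty$. This follows from \eqref{gap} and Step 2 of the proof of Theorem \ref{thm:lin}, applied to functions independent of $z$. The operator $\FL$ depends smoothly on $U$ and is covariant under rotations. Hence $G_1=-\FL^{-1}DM$ is smooth in $(t,x)$, and its trace on $\Sigma$ is a smooth family.

Write $F_1=G_1+m_1$ with $m_1\in\cN$. On $\Sigma$ define
\[
g^\eta=2Q(z\pa_nM+G_1,B)-J^\eta ,
\]
which is controlled by Lemmas \ref{lem:dB} and \ref{lem:J}. Let $m_*\in\cN_+$ be the far field of the solution of \eqref{lin} with source $g^0$ and datum $-G_1$. We require
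\begin{equation}\label{m1}
\FP Dm_1=-\FP DG_1\ \text{ in }[0,\tau]\times\Omega,\qquad m_1-m_*\in\cV_p\ \text{ on }\Sigma .
\end{equation}
Put $\psi=(1,v,|v|^2)$ and $m_1=M\,\psi\cdot a(t,x)$. Then \eqref{m1} is a symmetric hyperbolic system for $a$, with matrices $\int\psi\otimes\psi M\,dv$ and $\int v_j\psi\otimes\psi M\,dv$. The boundary is non-characteristic. By Theorem \ref{thm:lin}(iii), the boundary condition is maximal and strictly dissipative.

Extend the coefficients, the spaces $\cV_p$ and the data smoothly to $[-t_1,\tau]$, with $t_1>0$ small, so that the data vanish near $t=-t_1$. Zero initial data at $-t_1$ are then compatible to all orders. The classical existence and regularity theorem for such problems \cite{RM,BS} gives a $C^\infty$ solution $m_1$. We can now define $F_2\in\cN^\perp$ by \eqref{int}. The function $F^{\rm out}=M+\ep F_1+\ep^2F_2$ satisfies
\[
R^{\rm out}:=\ep DF^{\rm out}-Q(F^{\rm out},F^{\rm out})=O(\ep^3M^{\beta_0}).
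\]

Let $B_1+m^\eta$ solve \eqref{lin} with source $g^\eta$ and datum $-G_1$, where the far field $m^\eta$ has the same $\cN_-$ component as $m_1$. By \eqref{m1}, $m^0=m_1$. By Lemma \ref{lem:ctrl}, $B_1$ is controlled and $|m^\eta-m_1|_2\le C\eta|\log\eta|$. We choose $\eta=\ep^{4/5}$, so that
\begin{equation}\label{eta}
\ep\eta^{-1}=\ep^{1/5},\qquad \ep\eta|\log\eta|+\ep^2\eta^{-1/5}\le\ep^{7/4}.
\end{equation}

\smallskip
\noindent{\it Step 2. The error in $L^1$.} Let $F^\sharp$ be the function \eqref{exp}, and $R^\sharp=\ep DF^\sharp-Q(F^\sharp,F^\sharp)$. For almost every $v$, $F^\sharp$ belongs to $W^{1,r}_{t,x}$, so it is absolutely continuous along almost every characteristic. Put $M^0=M(t,\pi(x))$ and $D'=\pa_t+(\nabla\pi(x)v)\cdot\nabla_y$. If $d_0$ is small, then for $d\le2d_0$ each of $M$ and $M^0$ is at most $C_0$ times the other to the power $0.999$.

On the layer terms, $\ep D$ acts as $\xi\pa_z+\ep D'$. Where $\vartheta=1$, the equations of $B$ and $B_1$ therefore give
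\begin{align*}
R^\sharp-R^{\rm out}={}&\ep(D'B-J^\eta)+2\ep Q(m^\eta-m_1,B)+\ep^2D'B_1\\
&-2\ep^2Q(E,B)-2\ep Q(F^{\rm out}-M^0,B_1)-\ep^2Q(B_1,B_1).
\end{align*}
Here $\ep^2E=F^{\rm out}-M^0-\ep(z\pa_nM+F_1)(t,\pi(x))$, so $|E|\le C(1+z)^2M^{\beta_0}$.

We estimate the right side in $\|\cdot\|_{1,c,0.975}$, for fixed $(t,y)$. The difference $D'B-J^0$ is a combination of tangential derivatives of $B$ with coefficients $O(\ep z|v|)$. Hence the first two terms are $O(\ep^2+\ep\eta|\log\eta|)$. The third is $O(\ep^2\eta^{-1/5})$, by the Lipschitz bound in \eqref{ctrl}. The last three are $O(\ep^2\eta^{-1/5})$ by \eqref{hol}. The layer terms in the region $d\ge d_0$ are exponentially small in this norm. On $\gamma_-$ we have $F^\sharp-F_b=\ep(m_1-m^\eta)+\ep^2F_2$.

Let $\ell=|\log\ep|$. Define $F^{(0)}=F^\sharp$ for $|v|\le\ell$ and $F^{(0)}=M$ for $|v|>\ell$. The change is $O(\ep^3M^{0.975})$. Put $R^{(j)}=\ep DF^{(j)}-Q(F^{(j)},F^{(j)})$ and $m=\ep^{7/4}e^{-cz}+\ep^3$, which is slow in $X=(t,x)/\ep$ if $c$ is small. By \eqref{eta} we have proved
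\begin{equation}\label{L1}
[M^{-\beta_2}R^{(0)}]_1\le Cm,\qquad \sup_t\|M^{-\beta_2}R^{(0)}\|_{L^1_{x,v}}\le C\ep^{11/4},
\end{equation}
and $|F^{(0)}-F_b|\le C\ep^{7/4}M^{\beta_1}$ on $\gamma_-$. Since $|\ep\vartheta B_1|\le C\ep^{1/5}e^{-cz}M^{\beta_1}$, the function $F^{(0)}$ satisfies \eqref{a1}. Since $\|B_1\|_{q_2}\le C\eta^{-1/5}\le\ep^{-1/2}$, it satisfies \eqref{a3}.

\smallskip
\noindent{\it Step 3. From $L^1$ to $L^\infty$.} For $0\le j\le10$, let $F^{(j+1)}=M$ for $|v|>\ell$. For $|v|\le\ell$, let it solve
\begin{equation}\label{pic}
\big(\ep D+\nu[F^{(j)}]\big)F^{(j+1)}=Q_+(F^{(j)},F^{(j)}),
\end{equation}
with incoming datum $F_b$ and initial datum $F^{(0)}(0)$. We set $F_a=F^{(11)}$. For $|v|\le\ell$ we have $\ep|D\log M|\le\nu_0\lv$. So, as long as $\nu[F^{(j)}]\ge2\nu_0\lv$, the Duhamel integrals weighted by $M^{-\beta}$ are dominated by $\cT$.

The differences $G^{(j)}=F^{(j)}-M$ satisfy
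\[
\big(\ep D+\nu[F^{(j)}]\big)G^{(j+1)}=Q_+(F^{(j)}+M,G^{(j)})-\nu[G^{(j)}]M-\ep DM .
\]
By \eqref{bil} and Lemma \ref{lem:smooth}, the bound \eqref{a1} passes from $F^{(j)}$ to $F^{(j+1)}$, with larger constants. There are only eleven steps. Hence $\nu[F^{(j)}]\ge3\nu_0\lv$ throughout, if $\delta$ and $\ep$ are small.

Put $Y_j=F^{(j+1)}-F^{(j)}$ and $h_j=M^{-\beta_2}|Y_j|$. For $|v|\le\ell$,
\[
\big(\ep D+\nu[F^{(j)}]\big)Y_j=-R^{(j)},\qquad
R^{(j+1)}=\nu[Y_j]F^{(j+1)}-Q_+(F^{(j)}+F^{(j+1)},Y_j).
\]
The functions $Y_j$ vanish at $t=0$, and for $j\ge1$ they vanish on $\gamma_-$. Thus $[h_0]_1\le Cm$ by \eqref{L1}, and $h_{j+1}\le C\cT Kh_j$ by Lemma \ref{lem:ker}. Lemma \ref{lem:smooth} gives $h_{10}\le Cm$, which proves \eqref{a2} for $|v|\le\ell$. For $|v|>\ell$, both quantities in \eqref{a2} are at most $C\lv^3M^{\beta_1}\le\ep^3M^{\beta_2}$.

The operators $\cT$ and $K$ are also bounded on $L^\infty_tL^1_{x,v}$. So \eqref{L1} gives $\sup_t\|Y_j\|_{L^1_{x,v}}\le C\ep^{11/4}$. As $Y_j$ is bounded, its $L^2$ norm is $O(\ep^{11/8})$. This proves \eqref{a3}.

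\smallskip
\noindent{\it Step 4. The negative part.} Let $h=M^{-\beta_2}(F_a)_-$, which vanishes for $|v|>\ell$. We have $Q_+(F_a,F_a)\ge-2Q_+(|F_a|,(F_a)_-)$ and $F_b\ge0$. Duhamel's formula therefore gives
\[
h\le C_0\cT Kh+Cm',\qquad m'=\ep^{7/4}+e^{-\nu_0t/(4\ep)} .
\]
Given $V$, \eqref{a1} shows that $h=0$ for $|v|\le V$ when $\delta$ and $\ep$ are small. By \eqref{tail}, $\sup h/m'\le C_0V^{-1}\sup h/m'+C$. Taking $V=2C_0$ proves \eqref{a4}.

If $B=0$ at $t=0$, then the sources in \eqref{dB} and in its regularization vanish at that time. So $J^\eta$ and $B_1$ are bounded there uniformly in $\eta$, and $|F_a(0)-M|\le C\ep M^{\beta_1}$. Thus $F_a(0)$ can be negative only where $M^{0.02}\le C\ep$, and there $C\ep M^{\beta_1}\le C\ep^2M^{\beta_3}$.
\end{proof}

\subsection{Estimates on the remainder}
The remainder $f=F^\ep-F_a$ solves
\begin{equation}\label{feq}
\ep Df=2Q(F_a,f)+Q(f,f)-R_a,\qquad f=F_b-F_a\ \text{ on }\gamma_- .
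\end{equation}
In this subsection we assume \eqref{data}, and that $f$ exists on $[t_0,t_*]$ with
\begin{equation}\label{boot}
|f|\le\ep^{2/9}W .
\end{equation}
Put $\zeta=\chi(M/\ep^5)$ and $\hat f=\zeta f$. On the support of $\zeta$ we have $W\le2\ep^{-1/5}M$. Since $2/9>1/5$, it follows that $|\hat f|\le M/2$. Where $\zeta<1$ we have $W\le C\ep^{9/2}\mu$, because $M^{\beta_3}=M^{0.9}M^{0.06}$. Define
\[
G=M+\hat f,\qquad \phi=\log(G/M),\qquad \Phi=M\phi,\qquad \mathfrak h=G\phi-G+M,\qquad H(t)=\iint\mathfrak h\,dvdx .
\]
Up to absolute constants, $|\Phi|$ is comparable to $|\hat f|$, and $\mathfrak h$ is comparable to $\Phi^2/M$.

\begin{lemma}\label{lem:ent}
If $\delta=\delta(\cK)$ and $\ep$ are small, then $H(t)\le C\ep^{7/2}$ on $[t_0,t_*]$.
\end{lemma}

\begin{proof}
From \eqref{feq},
\begin{equation}\label{hat}
\ep D\hat f=Q(G,G)+2Q(F_a-M,\hat f)-R_a+\mathfrak e ,
\end{equation}
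where
\[
\mathfrak e=\ep fD\zeta+\zeta\,Q(2F_a+f+\hat f,f-\hat f)-(1-\zeta)\big[Q(2F_a+\hat f,\hat f)-R_a\big].
\]
By \eqref{bil} and the bound on $W$ where $\zeta<1$, we have $|\mathfrak e|\le C\ep^{9/2}\lv^3\mu$. We introduce
\[
\cD_1=\frac1\ep\int_\Omega|\Phi^\perp|_\nu^2\,dx,\qquad
\cD_2=\frac1\ep\int_\Omega\varpi^2|\Phi|_\nu^2\,dx,\qquad
\cD_3=\int_{\pa\Omega}\int_{\xi<0}|\xi|\,\mathfrak h\,dvdS .
\]

\noindent{\it Step 1. Relative entropy.} We have $D\mathfrak h=\phi\,D\hat f+(\phi-\hat f/M)\,DM$. On the support of $\phi$, $\lv^2\le C|\log\ep|$. So the integral of the second term is at most
\[
C\iint\lv^3\Phi^2M^{-1}\le CH+C\ep|\log\ep|\,\cD_1 .
\]
We insert \eqref{hat} in the first term. Since $\log M$ is a collision invariant and $|\phi|\le1$, the usual symmetrization and \eqref{gap} give
\begin{align*}
\int\phi\,Q(G,G)\,dv&=-\frac1{16\pi}\iiint|v-v_*|M(v)M(v_*)\,e^{\phi(v)+\phi(v_*)}\big(e^{\Delta\phi}-1\big)\Delta\phi\\
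&\le-c_0|\Phi^\perp|_\nu^2 .
\end{align*}
By \eqref{tri} and \eqref{a1},
\[
\Big|\int\phi\,Q(F_a-M,\hat f)\,dv\Big|\le(C_0\delta\varpi+C\ep)\,|\Phi|_\nu|\Phi^\perp|_\nu .
\]
By \eqref{a2} and $|\phi|\le1$,
\[
\frac1\ep\iint|\phi|\big(|R_a|+|\mathfrak e|\big)\le\delta^2\cD_2+CH+C\ep^{7/2}.
\]
The flux of $\mathfrak h$ through $\gamma_-$ is $O(\ep^6)$. Using also $|\Phi|_\nu\le C_0|\Phi|_2+|\Phi^\perp|_\nu$, we obtain
\begin{equation}\label{H}
H'+c_0\cD_1+\cD_3\le C_0\delta^2\cD_2+CH+C\ep^{7/2}.
\end{equation}

\noindent{\it Step 2. Hardy inequality.} Let
\[
I(t)=\int_\Omega\int_{|v|\le1}\varpi\,(v\cdot\nabla d)\,\hat f^2\,dvdx ,
\]
so that $|I|\le C_0H$. We have $v\cdot\nabla_x[\varpi\,v\cdot\nabla d]=-\ep^{-1}\varpi^2(v\cdot\nabla d)^2+O(1)$ for $|v|\le1$. Green's formula and Young's inequality give
\[
I'+\frac1{2\ep}\iint_{|v|\le1}\varpi^2(v\cdot\nabla d)^2\hat f^2\le C_0\cD_3+CH+C\ep^6+\frac2\ep\iint_{|v|\le1}(\ep D\hat f)^2 .
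\]
Now $|Q(G,G)|\le C_0M\iint|v-v_*|M(v_*)|\Delta\phi|\,d\omega dv_*$. By \eqref{gap}, its $L^2(|v|\le1)$ norm is at most $C_0|\Phi^\perp|_\nu$. The other terms of \eqref{hat} are bounded by \eqref{tri}, \eqref{a1} and \eqref{a2}. On the left side we use \eqref{fin} where $d<2d_0$. Elsewhere $\varpi\le C\ep$, so that region contributes at most $C\ep H+C\ep^2\cD_1$ to $\cD_2$. Hence
\begin{equation}\label{I}
I'+c_0\cD_2\le C_0(\cD_1+\cD_3)+C_0\delta^2\cD_2+CH+C\ep^{7/2}.
\end{equation}

Choose first $\kappa>0$ and then $\delta$ small, both depending only on $\cK$. Then $H+\kappa I$ is comparable to $H$, and \eqref{H} and \eqref{I} give $(H+\kappa I)'\le CH+C\ep^{7/2}$. By \eqref{data}, $H(t_0)\le C\ep^{7/2}$. Gronwall's inequality completes the proof.
\end{proof}

\begin{lemma}\label{lem:inf}
Under the same assumptions, $|f|\le C\ep^{1/4}W$ on $[t_0,t_*]$.
\end{lemma}

\begin{proof}
We have $|DW|\le C\lv^3M^{\beta_3}$. Also $\lv^2M^{\beta_3}\le\ep^{10}\mu$ once $|v|^2\ge C|\log\ep|$. Hence $\ep|DW|\le C\ep|\log\ep|\lv W\le\nu_0\lv W$. Write \eqref{feq} as
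\begin{equation}\label{duh}
\big(\ep D+\nu[F_a]\big)f=\mathsf K_{F_a}f+Q(f,f)-R_a .
\end{equation}
Since $|F_a|\le CM^{\beta_1}\le C\mu^2$, Lemma \ref{lem:ker} applies to both parts of $W$; for the second part we use it with the Gaussian $\mu^2$ in place of $M$. With \eqref{bil}, \eqref{data} and \eqref{a2}, the function $h=|f|/W$ satisfies
\[
h\le C\cT Kh+C\ep^{1/4}+C\|h\|_{L^\infty}^2 .
\]
By \eqref{boot}, the last term is at most $C\ep^{4/9}$. In the variables $X=(t,x)/\ep$, Lemma \ref{lem:ent} gives for each fixed $V$
\[
[\mathbf 1_{|v|\le V}h]_2\le C_V\,\ep^{-3/2}\sup_tH^{1/2}\le C_V\,\ep^{1/4}.
\]
Now apply Lemma \ref{lem:2inf}(b).
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} and Corollary \ref{cor}}
Consider the Duhamel form of \eqref{duh} in the space $WL^\infty$, on a time interval of length $c_1\ep$. The term $\mathsf K_{F_a}$ contributes an operator of norm at most $Cc_1$. By \eqref{bil}, the quadratic term contributes a bilinear map of norm at most $C$. For small $c_1$, the contraction principle gives a unique small solution for small data. Its norm is at most $C\|W^{-1}f\|_{L^\infty}$ at the initial time, plus $C\ep^{7/4}$.

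Suppose that the bound of Lemma \ref{lem:inf} holds on $[t_0,t_*]$. Since $1/4>2/9$, the solution extends to $t_*+c_1\ep$ and satisfies \eqref{boot} there. So the bound of Lemma \ref{lem:inf} holds on the longer interval, with the same constant. After finitely many steps we reach $\tau$. Moreover $\|f\|_{L^2_{x,v}}\le CH^{1/2}+C\ep^{9/2}$. This proves \eqref{rem}, and \eqref{conv} follows from \eqref{a1} and \eqref{a3}.

Let $F_0\ge0$ and $h=(F^\ep)_-/W$. We have $\nu[F^\ep]\ge2\nu_0\lv$ and $Q_+(F^\ep,F^\ep)\ge-2Q_+(|F_a|+|f|,Wh)$. If $h=0$ at some time, then on the following interval of length $c_1\ep$
\[
\|h\|_{L^\infty}\le C(c_1+\ep^{1/4})\|h\|_{L^\infty}.
\]
Hence $h\equiv0$. The assertions on $\max\{F_a(t_0),0\}$ follow from \eqref{a4} and the last part of Proposition \ref{prop:app}. This proves Theorem \ref{thm:main}.

For the corollary, extend $U(0)$ to a smooth state on $\R^3$ which is constant outside a compact set, and solve \eqref{Euler} backward for a short time $t_1$. At $t=0$ the equations determine all time derivatives on $\overline\Omega$. So we obtain a smooth extension of $U$ to $[-t_1,\tau]\times\overline\Omega$. If $t_1$ is small, it takes values in $\cK$ and satisfies $0<|s|<s_0$ on the boundary. Define the wall Maxwellian for $t<0$ by \eqref{sone}. For small $s_0$ its derivatives are $O(M^{\beta_0})$, and Theorem \ref{thm:bc}(ii) gives admissibility. Apply Theorem \ref{thm:main} on $[-t_1,\tau]$ with the initial time $0$. \qed

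\end{document}
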